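\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\let\Re\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\av}{\frac{1}{h}\sum_{\chi\in X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
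\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonvanishing of Class Group $L$-Functions]{Positive Proportion Nonvanishing of Class Group $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a totally real field $F$. We prove that, for every CM extension $E/F$ of
large discriminant, a positive proportion of the class group $L$-functions of
$E$ are nonzero at the central point. For imaginary quadratic fields this
removes the Euler product from Blomer's lower bound. The result extends to
unramified anticyclotomic Hecke characters of every quadratic extension of a
fixed number field.

We also prove that the proportion of these anticyclotomic $L$-functions
vanishing to order at least $m$ decays exponentially in $m$. In particular, the
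Dedekind zeta function of the Hilbert class field of an imaginary quadratic
field vanishes at $s=1/2$ to order at most a constant times the class number.
All results are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be an imaginary quadratic field of discriminant $-D$ and class number
$h_E$. The characters of its class group give $h_E$ $L$-functions of conductor
$D$, and one expects almost all of them to be nonzero at $s=1/2$. The family is
small compared with its conductor, and its behavior depends on which small
primes split in $E$.

Duke--Friedlander--Iwaniec \cite{DFI95} evaluated the first two moments, and
Templier \cite{Tem11} treated the second moment through Heegner points and
Eisenstein series. Fouvry--Iwaniec \cite{FI03} studied the low-lying zeros under
the Riemann hypothesis. Using a mollifier, Blomer \cite{Blo04} proved that, for
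large $D$,
\begin{equation}\label{blomer}
\#\{\chi\in\widehat{\Cl}_E:\ L(1/2,\chi)\neq0\}\gg h_E\prod_{p\mid D}\Big(1-\frac1p\Big).
\end{equation}
The product can be as small as a constant times $1/\log\log D$, so
\eqref{blomer} leaves open whether the proportion is always bounded below.

Less is known in higher degree. For CM fields, Masri \cite{Mas10} bounded the
number of nonzero central values from below by a small power of the
discriminant, and Yang \cite{Yan20} gave an effective nonvanishing theorem. For
fields of any degree with small regulator, Khayutin \cite{Kha20} obtained the
proportion $|\mathrm{disc}\,E|^{-1/4-\varepsilon}$.

In this paper we obtain a positive proportion for all quadratic extensions of
large discriminant of a fixed number field, with no condition on ramification
or on the splitting of primes. We also control the orders of the central zeros
that may remain.

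\subsection{The Twisted Second Moment}
Let $F$ be a number field of degree $d$. Let $E/F$ be a quadratic extension with
quadratic character $\eta$, let $D$ be the norm of its relative discriminant,
and put $Y:=2^{-d}D^{1/2}$.

Let $X$ be the group of unitary Hecke characters of $E$ that are trivial on
$\A_F^\times$ and on the maximal compact subgroup of $\A_E^\times$. Suppose that
exactly $n$ Archimedean places of $F$ split in $E$. At such a place we have
$\chi_v(a,b)=|a/b|^{i\tau_v}$, with the ordinary absolute value. Put
\[
\tau(\chi):=(\tau_v)\in\R^n,\qquad X(R):=\{\chi\in X:\ |\tau_v|\le R\text{ for all }v\}.
\]
The set $X(R)$ is finite. If $E/F$ is a CM extension, then $n=0$, and $X(R)=X$ is
the character group of $\Cl_E/\mathrm{im}(\Cl_F)$.

Let $\xi(s)$ be the completed Dedekind zeta function of $F$. With
$d_v=[F_v:\R]$, define
\begin{align*}
\gamma(s,\chi)&:=\prod_{v\mid\infty\text{ split}}\int_\R(\cosh x)^{-d_vs}e^{i\tau_vx}\,dx,
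\qquad Z(s):=\gamma(s,\mathbf 1)\frac{\zeta_E(s)}{\zeta_F(2s)},\\
P(\alpha,\chi)&:=Y^{\alpha}\,\frac{\xi(1+2\alpha)}{\zeta_F(1+2\alpha)}\,\gamma(1/2+\alpha,\chi)\,L(1/2+\alpha,\chi).
\end{align*}
Each factor of $\gamma(s,\chi)$ is a beta integral and is nonzero for
$\Re(s)>0$. Thus $P(\alpha,\chi)$ is holomorphic in $|\alpha|<1/2$, with the same
zeros there as $L(1/2+\alpha,\chi)$.

An integral ideal of $E$ is \emph{primitive} if no proper ideal of $\cO_F$ divides
it. Define a multiplicative function $\rho_{\alpha,\beta}$ on primitive ideals as
follows. For a prime $\fP$ of norm $q$, put $z=q^{-1/2-\alpha}$ and
$z'=q^{-1/2-\beta}$, and set
\begin{equation}\label{rho}
\rho_{\alpha,\beta}(\fP^k):=\frac{1-zz'}{1+zz'}\sum_{i\in\Z}z^{|i|}z'^{\,|k-i|}.
\end{equation}
In particular,
\begin{equation}\label{rho12}
\rho_{\alpha,\beta}(\fP)=\frac{z+z'}{1+zz'},\qquad
\rho_{\alpha,\beta}(\fP^2)=\frac{z^2+z'^2+zz'(1-zz')}{1+zz'}.
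\end{equation}
Finally, let $h$ be the volume of the compact group dual to $X$, normalized as in
\textsection\ref{sec:torus}. In the CM case, $h=\#X$.

\begin{thmx}\label{thmA}
There is $\delta=\delta(F)\in(0,1/10)$ with the following property. Let $D$ be
large, let $\fl$ be a primitive ideal with $N\fl\le D^\delta$, and suppose that
\begin{equation}\label{range}
|\alpha|,|\beta|\le 1/100,\qquad |\alpha|,\ |\beta|,\ |\alpha\pm\beta|\ge 1/\log D.
\end{equation}
Then
\begin{multline*}
\av P(\alpha,\chi)P(\beta,\chi)\chi(\fl)\\
=\sum_{\substack{\alpha'=\pm\alpha\\ \beta'=\pm\beta}}
\xi(1+2\alpha')\xi(1+2\beta')Y^{\alpha'+\beta'}Z(1+\alpha'+\beta')\rho_{\alpha',\beta'}(\fl)+O_F(D^{-\delta}).
\end{multline*}
\end{thmx}

\begin{remark}[Earlier Moment Formulas]
Over $\Q$, formulas of this kind go back to \cite{DFI95,Tem11}. The recent
preprint \cite{Yan26b} concerns a formula of Motohashi type for toric periods
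over number fields. We have not had access to its full text and do not use it,
and we claim no priority for the second moment as such. What we need from
Theorem \ref{thmA} is its uniformity in the shifts, and the fact that $\fl$ may
contain ramified primes.
\end{remark}

\subsection{Positive Proportion Nonvanishing}
Our main result is the following.

\begin{thmx}\label{thmB}
Let $F$ be a number field and let $R>0$. There are $c,D_0>0$, depending only on
$F$ and $R$, such that every quadratic extension $E/F$ with $D\ge D_0$ satisfies
\[
\#\{\chi\in X(R):\ L(1/2,\chi)\ne0\}\ge c\,\#X(R).
\]
\end{thmx}

In the CM case, $X$ has index at most $\#\Cl_F$ in $\widehat{\Cl}_E$. This gives the
following corollary.

\begin{cor}\label{corB}
Let $F$ be totally real. For every CM extension $E/F$ of sufficiently large
discriminant,
\[
\#\{\chi\in\widehat{\Cl}_E:\ L(1/2,\chi)\neq0\}\gg_F h_E .
\]
In particular, \eqref{blomer} holds without the product over $p\mid D$.
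\end{cor}

\begin{remark}[Real Quadratic Fields]
For $F=\Q$ and $E$ real, Theorem \ref{thmB} gives a positive proportion of
nonzero central values among the theta series of Maass attached to $E$, of level
$D$ and bounded Laplace eigenvalue.
\end{remark}

\subsection{Orders of Vanishing}
For an individual $\chi\in X(R)$, the usual count of zeros gives
\begin{equation}\label{trivord}
\ord_{s=1/2}L(s,\chi)\ll_{F,R}\log D .
\end{equation}
On average the order is bounded, and large orders are exponentially rare.

\begin{thmx}\label{thmC}
Let $F$ be a number field and let $R>0$. There are $c,D_0>0$, depending only on
$F$ and $R$, such that for $D\ge D_0$ and every $m\ge1$,
\[
\#\{\chi\in X(R):\ \ord_{s=1/2}L(s,\chi)\ge m\}\ll_{F,R}e^{-cm}\,\#X(R).
\]
\end{thmx}

Summing over $m$ and using class field theory, we save a factor $\log D$ over the
bound given by \eqref{trivord}.

\begin{cor}
Let $E^1$ be the Hilbert class field of an imaginary quadratic field $E$. Then
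$\ord_{s=1/2}\zeta_{E^1}(s)\ll h_E$, with an absolute implied constant.
\end{cor}

\subsection{Further Remarks}

\begin{remark}[Source of the Uniformity]
Our mollifier is a smooth truncation of the inverse Euler product over all split
and ramified primes up to a small power of $D$. We do not evaluate its central
moments asymptotically. Instead we show that the first is $\gg V\log D$ and the
second is $\ll(V\log D)^2$, where $V$ is the sieve density of those primes. The
unknown quantity $V$ then cancels. The proof uses neither a zero-free region for
$L(s,\eta)$ nor a lower bound for $L(1,\eta)$.
\end{remark}

\begin{remark}[Origins of the Methods]
Lemma \ref{lem:first} is the spherical case of the comparison between toric and
unipotent Fourier expansions in \cite[Theorem A]{Yan26a}. The regularization in
\textsection\ref{sec:second} follows \cite{Zag81,MV10,Tem11}. Mollifiers modeled on
Euler products come from sieve theory; compare \cite{RS15}. Theorem \ref{thmC} is
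an analogue of the theorem of Heath-Brown--Michel \cite{HM00} for newforms of
prime level.
\end{remark}

\begin{remark}[Limitations]
We do not compute the constants $c$, and the method does not give the expected
proportion $1-o(1)$. When $n>0$, it does not isolate the characters of finite
order in $X$.
\end{remark}

\subsection{Outline of the Paper}
\begin{itemize}
\item In \textsection\ref{sec:eis} we express $P(\alpha,\chi)$ as a toric period and
compute the twisted first moment.
\item In \textsection\ref{sec:weyl} we bound toric periods with polynomial dependence
on the level, and in \textsection\ref{sec:second} we prove Theorem \ref{thmA}.
\item In \textsection\ref{sec:moll}--\textsection\ref{sec:moments} we construct the
mollifier and estimate the mollified moments.
\item In \textsection\ref{sec:final} we prove Theorems \ref{thmB} and \ref{thmC}.
\end{itemize}

\subsection{Notation}
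Implied constants may depend on $F$, and $D$ is always sufficiently large. The
letter $A$ denotes a constant depending only on $F$, which may change from line to
line. We write $N$ for the absolute norm. The letter $\fp$ denotes a prime of $F$,
and we put $q=N\fp$ and $r=1+\eta(\fp)$. Thus $r=2,1,0$ according as $\fp$ is
split, ramified or inert. The function $\xi$ includes the discriminant factor, so
that $\xi(s)=\xi(1-s)$.

Let $G=\mathrm{PGL}_2/F$, let $B$ be the upper triangular subgroup, and let
$K=\prod_vK_v$ be the standard maximal compact subgroup of $G(\A_F)$. Let $K(\fq)$
be the principal congruence subgroup of level $\fq$, and let $\Delta$ be the
Laplacian of the symmetric space of $G(F_\infty)$. For a row vector $e\in F_v^2$,
let $\|e\|_v$ be the maximum norm if $v$ is finite, and the $d_v$-th power of the
Euclidean norm otherwise. Put $\|\cdot\|=\prod_v\|\cdot\|_v$ and
\[
y(g):=\frac{|\det g|}{\|(0,1)g\|^2}=\prod_vy_v(g_v),\qquad \hgt(g):=\max_{\sigma\in G(F)}y(\sigma g).
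\]
Reduction theory gives $\hgt(g)\gg1$.

\section{Eisenstein Series on the Torus}\label{sec:eis}

\subsection{Eisenstein Series}
Define, by meromorphic continuation,
\[
\cE(g,s):=\sum_{\sigma\in B(F)\backslash G(F)}y(\sigma g)^s,\qquad
\cE^*(g,\alpha):=\xi(1+2\alpha)\cE(g,1/2+\alpha).
\]
The function $\cE^*(g,\alpha)$ is holomorphic except for simple poles at
$\alpha=\pm1/2$, whose residues are constant in $g$. Its Fourier expansion gives
\begin{equation}\label{const}
\cE^*(g,\alpha)=\sum_\pm\xi(1\pm2\alpha)y(g)^{1/2\pm\alpha}+O(y(g)^{-10})\qquad(y(g)\gg1).
\end{equation}
The remainder is entire in $\alpha$. The bound is locally uniform in $\alpha$, and
it also holds for each Lie derivative of the remainder.

\subsection{The Torus}\label{sec:torus}
Identify $E$ with $F^2$ so that $1=(0,1)$. Multiplication embeds the torus
$T=E^\times/F^\times$ in $G$, and $T(F)$ is a set of representatives for
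$B(F)\backslash G(F)$.

Choose $g_E=(g_v)\in\mathrm{GL}_2(\A_F)$ as follows. At a finite place we require
$\cO_{E_v}g_v=\cO_v^2$. At an Archimedean place we require the squared Euclidean
norm of $eg_v$ to be $(|e_1|^2+|e_2|^2)/2$, where $e_1,e_2$ are the images of
$e\in E_v$ under the two $F_v$-algebra maps to $\mathbb C$. Comparing the Tamagawa
volumes of the unit balls in $\A_E$ and $\A_F^2$ gives $|\det g_E|=Y$.

Let $U=\prod_v U_v\subset T(\A_F)$ be the image of the maximal compact subgroup of
$\A_E^\times$. Then $g_E^{-1}Ug_E\subset K$. Put
\[
\cP:=T(\A_F)/U=\cP_{\mathrm{fin}}\times\R^n,\qquad \cC:=T(F)\backslash\cP .
\]
Here $\cP_{\mathrm{fin}}$ is the group of fractional ideals of $E$ modulo those of
$F$, and we represent each class by its primitive ideal. The coordinate at a
split Archimedean place is $x_v=\log|a/b|$. We give $\cP$ the product of counting
measure and Lebesgue measure. The group $\cC$ is compact with character group $X$,
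and $h$ is its volume.

A direct computation at each place gives, for $t=(\fm,x)\in\cP$,
\begin{equation}\label{height}
y(tg_E)=\frac{Y}{H(t)},\qquad H(t):=N\fm\cdot H_\infty(x),\qquad H_\infty(x):=\prod_v(\cosh x_v)^{d_v}.
\end{equation}
We write $H_v$ for the local factors of $H$. Note that $H(t^{-1})=H(t)$.

Hadamard's inequality and the product formula give $y(g)y(\sigma g)\le1$ for
$\sigma\in G(F)\smallsetminus B(F)$. Hence
\begin{equation}\label{inj}
H(t)\ge Y^2\qquad\text{for }1\ne t\in T(F).
\end{equation}
In particular, $T(F)$ embeds in $\cP$.

\begin{lemma}[Hecke]\label{lem:hecke}
For $\chi\in X$ we have
\begin{equation}\label{hecke}
\int_\cC\cE(tg_E,s)\chi(t)\,dt=Y^s\gamma(s,\chi)\frac{L(s,\chi)}{\zeta_F(2s)}.
\end{equation}
Consequently $h\asymp YL(1,\eta)$, and
\[
P(\alpha,\chi)=P(\alpha,\overline\chi)=Y^{-1/2}\int_\cC\cE^*(tg_E,\alpha)\chi(t)\,dt.
\]
\end{lemma}

\begin{proof}
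For $\Re(s)>1$, the integral unfolds by \eqref{height} to
$Y^s\int_\cP H(t)^{-s}\chi(t)\,dt$. This is unchanged when $\chi$ is replaced by
$\overline\chi$. Every integral ideal of $E$ is uniquely the product of a primitive
ideal and an integral ideal of $F$, which gives \eqref{hecke}. The estimate for $h$
follows by taking $\chi=\mathbf 1$ and comparing residues at $s=1$.
\end{proof}

\subsection{The First Moment}
\begin{lemma}\label{lem:first}
Let $\phi$ be a measurable function on $\R^n$ with $|\phi|\le1$, supported where
$H_\infty\le Y^{1/2}$. Put
\[
k(\chi):=\int_{\R^n}\phi(x)e^{i\tau(\chi)\cdot x}dx,\qquad J(\alpha):=\int_{\R^n}\phi(x)H_\infty(x)^{-1/2-\alpha}dx .
\]
Then $h^{-1}\sum_{\chi\in X}|k(\chi)|^2=\int|\phi|^2$. Moreover, for
$|\alpha|\le1/100$ and primitive $\fm$ with $N\fm\le Y^{1/2}$,
\[
\av k(\chi)P(\alpha,\chi)\chi(\fm)=\sum_\pm\xi(1\pm2\alpha)Y^{\pm\alpha}N\fm^{-1/2\mp\alpha}J(\pm\alpha)+O(Y^{-1/3}).
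\]
\end{lemma}

\begin{proof}
We have $H_\infty(x-x')\le2^dH_\infty(x)H_\infty(x')$. By \eqref{inj}, the support of
$\phi$ therefore embeds in $\cC$, and the first assertion is Plancherel's formula.

By Lemma \ref{lem:hecke} and Fourier inversion on $\cC$,
\[
\av P(\alpha,\chi)\chi(t)=Y^{-1/2}\cE^*(t^{-1}g_E,\alpha).
\]
Take $t=(\fm,x)$ with $x$ in the support of $\phi$. Then $y(t^{-1}g_E)\ge1$, so
\eqref{const} applies. Now integrate against $\phi$, whose support has volume
$O((\log Y)^n)$.
\end{proof}

Apply the first assertion to the restriction of $e^{-i\tau_0\cdot x}$ to $[-1,1]^n$.
This gives, uniformly in $\tau_0\in\R^n$,
\begin{equation}\label{count}
\#\{\chi\in X:\ \tau(\chi)\in\tau_0+[-1,1]^n\}\ll h .
\end{equation}

\section{Estimates for Toric Periods}\label{sec:weyl}

Give $U$ volume $1$, so that $T(F)\backslash T(\A_F)$ has volume $h$, and put
\[
\cW(\psi):=\int_{T(F)\backslash T(\A_F)}\psi(tg_E)\,dt.
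\]
The following is a form of Duke's theorem \cite{Duk88}; see also \cite{CU05}. We
include the proof because we need the dependence on the level.

\begin{prop}\label{prop:weyl}
There is $\delta_0>0$ with the following property. Let $\psi$ be a smooth function
on $G(F)\backslash G(\A_F)$, right invariant under $K_\infty K(\fq)$, which lies in
$L^2$ together with all its Lie derivatives. Suppose that $\psi$ is orthogonal to
the one-dimensional automorphic representations. Then
\[
Y^{-1}\cW(\psi)\ll D^{-\delta_0}N\fq^A\,\|(1-\Delta)^A\psi\|_2 .
\]
\end{prop}

\begin{proof}
We use the following results, where $C(\cdot)$ is the analytic conductor.
\begin{itemize}
\item There is $\delta_1>0$ such that $L(1/2,\pi)\ll C(\pi)^{1/4-\delta_1}$ for unitary
automorphic $\pi$ on $\mathrm{GL}_1/F$ or $\mathrm{GL}_2/F$ \cite[Theorem 1.1]{MV10}.
\item We have $L(1,\pi,\Ad)^{-1}\ll C(\pi)^A$ for cuspidal $\pi$ on $G$, and
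$L(1,\nu)^{-1}\ll C(\nu)^A$ for unitary Hecke characters $\nu$ \cite{Bru06}.
\item The exponent $7/64$ is admissible towards the Ramanujan conjecture \cite{BB11}.
\end{itemize}

Expand $\psi$ spectrally, using orthonormal bases of $K_\infty K(\fq)$-invariant pure
tensors. The expansion converges locally uniformly \cite[\textsection2.2]{MV10}, and
only cusp forms and unitary Eisenstein series occur. Let $\varphi$ be one of these,
and let $\lambda\ge1$ be its eigenvalue under $1-\Delta$. Its representation has
conductor $\ll(N\fq\,\lambda)^A$. The spectral measure of the basis vectors with
eigenvalue at most $\lambda$ is also $\ll(N\fq\,\lambda)^A$. By Cauchy--Schwarz and
Plancherel, it therefore suffices to prove
\begin{equation}\label{single}
\cW(\varphi)\ll_\varepsilon Y^{1/2}D^{1/4-\delta_1+\varepsilon}(N\fq\,\lambda)^A .
\end{equation}

Let $S$ consist of the Archimedean places, the divisors of $\fq$, and the places
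ramified in $E$. The finite Euler factors at $S$ of the $L$-values below change them
by a factor $\ll_\varepsilon(DN\fq)^\varepsilon$. A constant raised to the power $\#S$
satisfies the same bound.

Suppose that $\varphi=\otimes\varphi_v$ lies in a cuspidal representation $\pi$, with
unit vectors $\varphi_v$. In our measures, Waldspurger's formula
\cite[Proposition 7]{Wal85} reads
\[
|\cW(\varphi)|^2=c_F\,h\,\frac{\zeta_F^S(2)L^S(\frac12,\pi)L^S(\frac12,\pi\otimes\eta)}{L^S(1,\eta)L^S(1,\pi,\Ad)}
\prod_{v\in S}\int_{T(F_v)}\langle\pi_v(g_v^{-1}tg_v)\varphi_v,\varphi_v\rangle\,dt,
\]
where $c_F$ depends only on $F$. If $v$ does not split, then $T(F_v)$ has volume at
most $2$, and the local integral is at most $2$. If $v\in S$ splits, then it is
Archimedean or divides $\fq$. The decay of matrix coefficients
\cite[\textsection2.5]{MV10} bounds the integrand by $O(N\fq_v^AH_v(t)^{-1/4})$, so the
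local integral is $O(N\fq_v^A)$. Since $h/L(1,\eta)\asymp Y$ and
$C(\pi\otimes\eta)\ll C(\pi)D^2$, we obtain \eqref{single}.

Suppose that $\varphi$ is the Eisenstein series attached to a unit vector
$f=\otimes f_v$ in $\nu\boxplus\nu^{-1}$, with $\nu$ unitary. Unfolding as in Lemma
\ref{lem:hecke} and continuing analytically, we get
\[
\cW(\varphi)=\frac{L^S(\frac12,\nu)L^S(\frac12,\nu\eta)}{L^S(1,\nu^2)}\prod_{v\notin S}f_v(g_v)\prod_{v\in S}\int_{T(F_v)}f_v(tg_v)\,dt .
\]
Here
\[
|f_v(tg_v)|\le[K_v:K_v(\fq)]^{1/2}\,|\det g_v|_v^{1/2}H_v(t)^{-1/2},
\]
where the index is read as $1$ for $v\nmid\fq$. Since $\int_{T(F_v)}H_v^{-1/2}\ll1$
and $|\det g_E|=Y$, we again obtain \eqref{single}.
\end{proof}

\section{The Twisted Second Moment}\label{sec:second}

Assume \eqref{range}. For $\fn\mid\fl$, choose an idele $t_\fn$ of $E$ which generates
$\fn$ and equals $1$ at the places not dividing $\fn$. Put
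$u_\fn:=g_E^{-1}t_\fn g_E$. Lemma \ref{lem:hecke} and Plancherel's formula give
\begin{equation}\label{planch}
\av P(\alpha,\chi)P(\beta,\chi)\chi(\fl)=Y^{-1}\,\cW\big(g\mapsto\cE^*(g,\alpha)\cE^*(gu_\fl,\beta)\big).
\end{equation}
We remove the growth of the integrand by subtracting translates of spherical
Eisenstein series.

\subsection{A Local Identity}
\begin{lemma}\label{lem:local}
Let $|\alpha|,|\beta|\le1/100$. There are numbers $c_{\alpha,\beta}(\fn)$, for
$\fn\mid\fl$, such that
\[
y(g)^{1/2+\alpha}y(gu_\fl)^{1/2+\beta}=\sum_{\fn\mid\fl}c_{\alpha,\beta}(\fn)\,y(gu_\fn)^{1+\alpha+\beta}
\]
for all $g$. They satisfy $\sum_\fn c_{\alpha,\beta}(\fn)=\rho_{\alpha,\beta}(\fl)$ and
$\sum_\fn|c_{\alpha,\beta}(\fn)|\ll N\fl^A$. Moreover,
$N\fl^{-1}\le y(gu_\fn)/y(g)\le N\fl$.
\end{lemma}

\begin{proof}
All assertions are multiplicative, so let $\fl=\fP^k$ lie over the place $v$. The
$\cO_v$-module $\fP^{-k}/\cO_{E_v}$ is cyclic. Hence, in a suitable basis of $\cO_v^2$,
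\[
\|(e_1,e_2)u_{\fP^j}\|_v=\max(|e_1|_v,q^{-j}|e_2|_v),\qquad|\det u_{\fP^j}|_v=q^{-j}\qquad(0\le j\le k).
\]
So for each $g$ there are $y_0>0$ and $i\in\{0,\dots,k\}$ such that
$y(gu_{\fP^j})=y_0q^{-|i-j|}$ for $0\le j\le k$. This proves the last assertion.

With $z,z'$ as in \eqref{rho}, it remains to solve
\begin{equation}\label{system}
z^{|i|}z'^{\,|k-i|}=\sum_{j=0}^kc_j\,(zz')^{|i-j|}\qquad(0\le i\le k).
\end{equation}
The matrix $((zz')^{|i-j|})$ has a tridiagonal inverse. Its entries are $O(1)$, since
$|zz'|\le2^{-0.98}$. Thus \eqref{system} has a solution with $c_j\ll1$. As $i$ moves
away from $[0,k]$, each step multiplies both sides of \eqref{system} by $zz'$. The
identity therefore holds for all $i\in\Z$, and summing over $i$ gives
$\sum_jc_j=\rho_{\alpha,\beta}(\fP^k)$.
\end{proof}

\subsection{Regularization}
For $\alpha'=\pm\alpha$ and $\beta'=\pm\beta$, put
\[
\cE_{\alpha',\beta'}(g):=\xi(1+2\alpha')\xi(1+2\beta')\sum_{\fn\mid\fl}c_{\alpha',\beta'}(\fn)\,\cE(gu_\fn,1+\alpha'+\beta').
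\]
Write $f_1(g)=\cE^*(g,\alpha)$ and $f_2(g)=\cE^*(gu_\fl,\beta)$, and define
\[
\psi:=f_1f_2-\sum_{\alpha',\beta'}\cE_{\alpha',\beta'} .
\]
This function is right invariant under $K_\infty K(\fq)$, where $\fq$ is the relative
norm of $\fl$.

\begin{lemma}\label{lem:reg}
The function $\psi$ and each of its Lie derivatives are
$O(N\fl^A(\log D)^3\hgt(g)^{1/50})$. Moreover, $\psi$ is orthogonal to the
one-dimensional automorphic representations.
\end{lemma}

\begin{proof}
We may assume that $y(g)=\hgt(g)$. By \eqref{range}, each pole of $\xi$ or of $\cE$
contributes at most a factor $O(\log D)$. If $y(g)\le N\fl$, then
$\hgt(gu_\fn)\le N\fl^2$, and \eqref{const} bounds every term separately. If
$y(g)>N\fl$, then $y(gu_\fn)\ge1$, and \eqref{const} applies at every point $gu_\fn$.
The terms containing $y^{1+\alpha'+\beta'}$ cancel identically by Lemma
\ref{lem:local}. What remains is $O(N\fl^A(\log D)^3y(g)^{1/50})$, and the same holds
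after differentiation.

For the second assertion, consider the vector field
\[
\mathbf v:=f_2\nabla f_1-f_1\nabla f_2-\sum_{\alpha',\beta'}\frac{\alpha'-\beta'}{1+\alpha'+\beta'}\,\nabla\cE_{\alpha',\beta'}
\]
on $G(F)\backslash G(\A_F)/K_\infty K(\fq)$. The ratio $y(gu_\fl)/y(g)$ does not depend
on $g_\infty$. Hence the leading terms cancel as before, and
$|\mathbf v|\ll_{\fl,D}\hgt^{1/50}$. In particular, $\mathbf v$ is integrable.

We have $\Delta y^s=c\,s(s-1)y^s$ for a constant $c>0$. It follows that
\[
\operatorname{div}\mathbf v=c\,(\alpha^2-\beta^2)\,\psi .
\]
Apply the divergence theorem with cutoff functions tending to $1$ whose gradients
tend uniformly to $0$. Since $\alpha^2\ne\beta^2$, we find that $\psi$ has integral
zero on every connected component. One-dimensional automorphic forms of this level
are constant on components, so the assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
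The function $\hgt^{1/50}$ is square integrable. By Proposition \ref{prop:weyl} and
Lemma \ref{lem:reg},
\[
Y^{-1}\cW(\psi)\ll D^{-\delta_0}N\fl^A(\log D)^3\ll D^{-\delta}
\]
if $\delta$ is small enough. Since $tg_Eu_\fn=tt_\fn g_E$, formula \eqref{hecke} and
Lemma \ref{lem:local} give
\[
Y^{-1}\cW(\cE_{\alpha',\beta'})=\xi(1+2\alpha')\xi(1+2\beta')Y^{\alpha'+\beta'}Z(1+\alpha'+\beta')\rho_{\alpha',\beta'}(\fl).
\]
Theorem \ref{thmA} now follows from \eqref{planch}. \qed

\section{The Mollifier}\label{sec:moll}

\subsection{Construction}
We use two constants, $b\ge61$ and $0<\kappa\le\delta/(16b)$. The constant $b$ is
fixed in Lemma \ref{lem:S}, and then $\kappa$ is fixed in Proposition
\ref{prop:lower}. Both depend only on $F$. Put
\[
w:=D^\kappa,\qquad\ell:=\log w,\qquad V:=\exp\Big(-\sum_{q\le w}\frac rq\Big).
\]
Sums and products indexed by $q$ run over the primes of $F$. Mertens' theorem gives
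$\ell^{-2}\ll V\le1$. Define
\[
\Omega(u):=w^{bu}\Big(\frac{w^u-1}{u\ell}\Big)^{30},\qquad
W(x):=\frac1{2\pi i}\int_{(1)}x^{-u}\,\Omega(u)\frac{du}{u}.
\]
Thus $W(x)$ is the probability that $x<w^{b+U_1+\dots+U_{30}}$, where the $U_i$ are
independent and uniform on $[0,1]$. So $0\le W\le1$, and $W(x)=0$ for $x\ge w^{2b}$.
We also have
\begin{equation}\label{Omega}
\Omega(u)\ll w^{b\Re(u)}\max(1,w^{30\Re(u)})\,(1+|u|\ell)^{-30}.
\end{equation}

Let $0\le a\le10^{-3}$. For a prime $\fP$ above a split or ramified prime $\fp$, put
\[
\mu_a(\fP):=-m_\fp,\qquad m_\fp:=\frac{q^{-1/2-a}}{1+(r-1)q^{-1-2a}}.
\]
Let $\fm$ run over the products of such primes with $q\le w$, taking at most one
prime above each $\fp$, and extend $\mu_a$ multiplicatively. The mollifier is
\[
M_a(\chi):=\sum_\fm x_\fm\chi(\fm),\qquad x_\fm:=\mu_a(\fm)W(N\fm).
\]
It is real, because conjugating $\fm$ conjugates $\chi(\fm)$. Counting ideals
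trivially gives
\begin{equation}\label{l1}
\sum_\fm|x_\fm|\ll w^{4b}\le D^{\delta/4}.
\end{equation}

\subsection{Euler Products}
The mollified moments involve the sums
\[
S_1(\alpha):=\sum_\fm x_\fm N\fm^{-1/2-\alpha},\qquad
S_2(\alpha,\beta):=\sum_{\fm_1,\fm_2}x_{\fm_1}x_{\fm_2}\,\rho_{\alpha,\beta}(\fm_1\fm_2^{-1}),
\]
where $\fm_1\fm_2^{-1}$ is taken in $\cP_{\mathrm{fin}}$. By the definition of $W$,
\begin{equation}\label{mellin}
\begin{aligned}
S_1(\alpha)&=\frac1{2\pi i}\int V_1(\alpha+u)\,\Omega(u)\frac{du}u,\\
S_2(\alpha,\beta)&=\frac1{(2\pi i)^2}\iint V_2(\alpha,\beta;u_1,u_2)\,\Omega(u_1)\Omega(u_2)\frac{du_1du_2}{u_1u_2},
\end{aligned}
\end{equation}
over vertical lines to the right of $0$. Here
\begin{align*}
V_1(u)&:=\prod_{q\le w}\big(1-rm_\fp q^{-1/2-u}\big),\\
V_2(\alpha,\beta;u_1,u_2)&:=\prod_{q\le w}\Big(1-rm_\fp(q^{-u_1}+q^{-u_2})\rho_{\alpha,\beta}(\fP)\\
&\hspace{8em}+rm_\fp^2q^{-u_1-u_2}\big(1+(r-1)\rho_{\alpha,\beta}(\fP^2)\big)\Big).
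\end{align*}

Let $Z_\fp(s)$ be the Euler factor of $Z(s)$. It equals $(1+q^{-s})/(1-q^{-s})$,
$1+q^{-s}$ or $1$ according as $r=2,1,0$. The choice of $m_\fp$ gives the exact
identity
\begin{equation}\label{exact}
V_2(a,a;0,0)\prod_{q\le w}Z_\fp(1+2a)=V_1(a)^2 .
\end{equation}
Indeed, put $t=q^{-1-2a}$ and use \eqref{rho12}. For $r=2$, the local factors of
$V_1(a)$ and $V_2(a,a;0,0)$ are $(1-t)/(1+t)$ and its cube. For $r=1$, they are $1-t$
and $(1-t)^2/(1+t)$.

For $\Re(u)\ge-1/\ell$, Mertens' estimates over $F$ give
\begin{equation}\label{mertens}
\sum_{q\le w}\frac{|q^{-u}-1|}{q}\le4\log(2+|u|\ell)+O(1).
\end{equation}
To see this, use $|q^{-u}-1|\ll|u|\log q$ when $|u|\log q\le1$, and $|q^{-u}-1|\le4$
otherwise.

Let $|\alpha|,|\beta|\le1/100$ and $\Re(u),\Re(u_j)\ge-1/100$. The local factor of
$V_1(u)$ is $1-rq^{-1-a-u}+O(q^{-3/2})$. By \eqref{rho12}, that of $V_2$ is
\[
1+\frac rq\big(q^{-e_0}-q^{-e_1}-q^{-e_2}-q^{-e_3}-q^{-e_4}\big)+O(q^{-3/2}).
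\]
Here $e_0=2a+u_1+u_2$, and $e_1,\dots,e_4$ are the numbers $a+u_j+\alpha$ and
$a+u_j+\beta$. Since $r\le2$, it follows from \eqref{mertens} that
\begin{equation}\label{Vupper}
V_1(u)\ll V(2+|a+u|\ell)^8,\qquad V_2\ll V^3\prod_{i=0}^4(2+|e_i|\ell)^8,
\end{equation}
provided that $a+u$ and the $e_i$ have real part at least $-1/\ell$. The local factors
in \eqref{exact} are positive and bounded below, so in the same way
\begin{equation}\label{Vlower}
V_1(a)\gg V(2+a\ell)^{-8},\qquad V_2(a,a;0,0)\gg V^3(2+a\ell)^{-24}.
\end{equation}
The constants in \eqref{Omega}, \eqref{Vupper} and \eqref{Vlower} do not depend on $b$
or $\kappa$.

\begin{lemma}\label{lem:S}
For a suitable $b=b(F)$ the following hold, with constants independent of $\kappa$.
\begin{enumerate}
\item If $1/\ell\le\theta\le1/100$ and $a,|\alpha|,|\beta|\le\theta$, then
$S_1(\alpha)\ll Vw^{2b\theta}$ and $S_2(\alpha,\beta)\ll V^3w^{3b\theta}$.
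\item If $a=0$, then $S_1(0)\gg V$ and $S_1'(0)\ll V\ell$.
\item If $a\ge1/\ell$, then
\[
S_1(a)=V_1(a)\big(1+O(w^{-a})\big),\qquad S_2(a,a)=V_2(a,a;0,0)\big(1+O(w^{-a})\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take all lines in \eqref{mellin} at real part $\theta$. In \eqref{Vupper},
each variable of integration contributes at most $(1+|u|\ell)^{24}$, so the integrals
converge by \eqref{Omega}. Since $(\theta\ell)^{40}\ll w^\theta$, we obtain
$S_1\ll Vw^{(b+31)\theta}$ and $S_2\ll V^3w^{(2b+61)\theta}$.

For (2), move the line to $\Re(u)=-1/\ell$. This gives $S_1(0)=V_1(0)+O(e^{-b}V)$, with
a constant independent of $b$. By \eqref{Vlower}, we may fix $b\ge61$ so large that
$S_1(0)\ge V_1(0)/2$. The bound for $S_1'(0)$ follows from (1) with $\theta=1/\ell$ and
Cauchy's estimate.

For (3), move the line to $\Re(u)=-a$. This gives
$S_1(a)=V_1(a)+O(Vw^{-ba}(a\ell)^8)$. For $S_2$, start with both lines at real part
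$1/\ell$ and move $u_1$ to real part $-a$. In the residue at $u_1=0$, do the same with
$u_2$. This gives
\[
S_2(a,a)=V_2(a,a;0,0)+O\big(V^3w^{-ba}(a\ell)^{40}\big).
\]
Now use \eqref{Vlower} and $(a\ell)^{64}\ll w^a$.
\end{proof}

\subsection{The Zeta Factor}
\begin{lemma}\label{lem:Z}
Let $\sigma=\Re(s)$. For $1/\log D\le|s-1|\le1/10$, we have
\[
Z(s)\ll_\kappa V^{-1}D^{\frac23\max(0,1-\sigma)} .
\]
\end{lemma}

\begin{proof}
It suffices to bound $\zeta_E(s)$. Put $\sigma_0=1+1/\log D$. Then
\[
\zeta_E(\sigma_0)\ll V^{-1}\exp\Big(2\sum_{q>w}q^{-\sigma_0}\Big)\ll_\kappa V^{-1},
\]
which settles the case $\sigma\ge\sigma_0$. The function
\[
\frac{s-1}{s-1-2/\log D}\,e^{(s-1)^2}\zeta_E(s)
\]
is holomorphic and bounded on $-1/2\le\sigma\le\sigma_0$. It is $O(\zeta_E(\sigma_0))$
on the right edge, where the fraction has modulus $1$. It is $O(D)$ on the left edge,
by the functional equation. The three lines theorem bounds it by
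$O(\zeta_E(\sigma_0)D^{2(\sigma_0-\sigma)/3})$. Finally, the fraction has modulus at
least $1/3$ when $|s-1|\ge1/\log D$.
\end{proof}

\section{Mollified Moments}\label{sec:moments}

Lemma \ref{lem:first} and \eqref{l1} give
\begin{equation}\label{M1}
\av k(\chi)P(\alpha,\chi)M_a(\chi)=\sum_\pm\xi(1\pm2\alpha)Y^{\pm\alpha}S_1(\pm\alpha)J(\pm\alpha)+O(D^{-\delta}).
\end{equation}
Define the holomorphic function
\[
Q(\alpha,\beta):=\av P(\alpha,\chi)P(\beta,\chi)M_a(\chi)^2,
\]
and put
\[
Q_0(\alpha,\beta):=\xi(1+2\alpha)\xi(1+2\beta)Y^{\alpha+\beta}Z(1+\alpha+\beta)S_2(\alpha,\beta).
\]
In the range \eqref{range}, Theorem \ref{thmA} and \eqref{l1} give
\begin{equation}\label{M2}
Q(\alpha,\beta)=\sum_{\pm,\pm}Q_0(\pm\alpha,\pm\beta)+O(D^{-\delta/2}).
\end{equation}

\subsection{The First Moment at the Center}
Fix a smooth, compactly supported, even function $\phi_0\colon\R^n\to[0,1]$ equal to
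$1$ on $[-1,1]^n$. For $0<\lambda\le1$, let $k_\lambda$ be the function $k$ attached to
$\phi(x)=\phi_0(\lambda x)$. If $n=0$, then $k_\lambda=1$.

\begin{prop}\label{prop:lower}
For a suitable $\kappa=\kappa(F)$, and for $D$ large in terms of $F$ and $\lambda$,
\[
\av k_\lambda(\chi)P(0,\chi)M_0(\chi)\gg V\log D .
\]
The implied constant does not depend on $\lambda$.
\end{prop}

\begin{proof}
Write $\xi(1+s)=\xi_{-1}/s+\xi_0+O(s)$, where $\xi_{-1}>0$. At $\alpha=0$, the main term
of \eqref{M1} is
\[
(\xi_{-1}\log Y+2\xi_0)\,S_1(0)J(0)+\xi_{-1}\,(S_1J)'(0).
\]
We have $J(0)\asymp1$ and $J'(0)\ll1$, uniformly in $\lambda$. By Lemma \ref{lem:S}, the
first term is $\gg V\log D$ and the second is $O(\kappa V\log D)$. Neither constant
depends on $\kappa$. We fix $\kappa$ so small that the second term is at most half of
the first.
\end{proof}

From now on $b$ and $\kappa$ are fixed.

\subsection{The Second Moment Near the Center}
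\begin{prop}\label{prop:upper}
Let $1/\ell\le\theta\le1/200$ and $a\le\theta$. For $|\alpha|\le\theta$,
\[
\av|P(\alpha,\chi)M_a(\chi)|^2\ll\theta^{-2}V^2D^{4\theta}.
\]
\end{prop}

\begin{proof}
The left side is $Q(\alpha,\overline\alpha)$. By the maximum principle, it suffices to
bound $Q(\alpha,\beta)$ for $|\alpha|=\theta$ and $|\beta|=2\theta$. There \eqref{range}
holds. By Lemmas \ref{lem:S} and \ref{lem:Z}, each main term of \eqref{M2} is
\[
\ll\theta^{-2}\cdot D^{3\theta/2}\cdot V^{-1}D^{2\theta}\cdot V^3w^{6b\theta}\le\theta^{-2}V^2D^{4\theta}.
\]
The error term is smaller, since $V\gg\ell^{-2}$.
\end{proof}

\subsection{The Variance to the Right of the Center}
Let $1/\ell\le a\le10^{-3}$. Let $\phi$ be the restriction of $H_\infty^{-1/2-a}$ to the
set where $H_\infty\le Y^{1/2}$, and let $k$ and $J$ be as in Lemma \ref{lem:first}. Put
$I:=\gamma(1+2a,\mathbf 1)\asymp1$. Since $H_\infty^{-1/4}$ is integrable,
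\begin{equation}\label{trunc}
k(\chi)=\gamma(1/2+a,\chi)+O(Y^{-1/8}),\qquad J(a)=\int\phi^2=I+O(Y^{-1/8}).
\end{equation}
Define
\[
\Psi(\chi):=\frac{P(a,\chi)M_a(\chi)}{\xi(1+2a)Y^aV_1(a)} .
\]

\begin{prop}\label{prop:var}
We have $h^{-1}\sum_{\chi\in X}|\Psi(\chi)-k(\chi)|^2\ll w^{-a}$.
\end{prop}

\begin{proof}
Both $\Psi$ and $k$ are real. We show that the averages of $k^2$, $k\Psi$ and $\Psi^2$
all equal $I+O(w^{-a})$. Since $w^{-a}\ge D^{-\kappa/1000}$, the errors $Y^{-1/8}$ and
$D^{-\delta/2}$ are admissible, even after multiplication by a power of $\ell$.

For $k^2$, use Lemma \ref{lem:first} and \eqref{trunc}.

For $k\Psi$, use \eqref{M1} with $\alpha=a$. The term with the sign $+$ contributes
$I+O(w^{-a})$, by Lemma \ref{lem:S}(3) and \eqref{trunc}. By Lemma \ref{lem:S}(1) and
\eqref{Vlower}, the other term contributes $O(D^{-a}w^{2ba}(a\ell)^8)$, which is
$O(w^{-a})$.

For $\Psi^2$, note that $Q(a,\beta)-Q_0(a,\beta)$ is holomorphic on the disc
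$|\beta-a|\le a/2$, and that \eqref{range} holds on its boundary. There, Lemma
\ref{lem:Z} gives
\[
Y^{\alpha'+\beta'}Z(1+\alpha'+\beta')\ll V^{-1}D^{2a/3}
\]
for each of the three pairs $(\alpha',\beta')=(a,-\beta)$, $(-a,\beta)$, $(-a,-\beta)$.
Indeed, the exponent of $D$ is at most $a/4+a/3$ for the first two pairs, and it is
$\Re(a+\beta)/6$ for the third. By \eqref{M2}, Lemma \ref{lem:S}(1) with $\theta=2a$, and
the maximum principle,
\[
Q(a,a)=Q_0(a,a)+O\big(a^{-2}V^2D^{2a/3}w^{6ba}+D^{-\delta/2}\big).
\]
We divide by $(\xi(1+2a)Y^aV_1(a))^2\gg a^{-2}D^aV^2(a\ell)^{-16}$. Since
$(6b+2)\kappa\le1/3$, the error becomes $O(w^{-a})$. By Lemma \ref{lem:S}(3) and
\eqref{exact}, the main term becomes
\[
\frac{Z(1+2a)S_2(a,a)}{V_1(a)^2}=I\big(1+O(w^{-a})\big)\prod_{q>w}Z_\fp(1+2a).
\]
Chebyshev's bound gives $\sum_{q>w}q^{-1-2a}\ll w^{-2a}/(a\ell)$, so the last product is
$1+O(w^{-a})$.
\end{proof}

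\section{Nonvanishing and Orders of Vanishing}\label{sec:final}

\subsection{Proof of Theorem \ref{thmB}}
Proposition \ref{prop:upper}, with $a=0$ and $\theta=1/\ell$, gives
\[
\av|P(0,\chi)M_0(\chi)|^2\ll(V\log D)^2 .
\]
By Proposition \ref{prop:lower} and the Cauchy--Schwarz inequality, there is
$c_1=c_1(F)>0$, independent of $\lambda$, such that
\[
\sum_{\chi\in X:\ L(1/2,\chi)\ne0}|k_\lambda(\chi)|^2\ge c_1h .
\]
If $n=0$, this is the theorem.

In general, $k_\lambda(\chi)=\lambda^{-n}\widehat\phi_0(\tau(\chi)/\lambda)$, and
$\widehat\phi_0$ decays rapidly. By \eqref{count}, we may fix $\lambda=\lambda(F,R)$ so
small that the characters outside $X(R)$ contribute at most $c_1h/2$. Since
$k_\lambda\ll\lambda^{-n}$, we obtain
\[
\#\{\chi\in X(R):\ L(1/2,\chi)\ne0\}\gg_Rh .
\]
On the other hand, \eqref{count} gives $\#X(R)\ll_Rh$. This proves Theorem \ref{thmB},
and also shows that $\#X(R)\asymp_Rh$. \qed

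\subsection{Proof of Theorem \ref{thmC}}
Here implied constants may also depend on $R$. Let $1/\ell\le a\le10^{-3}$, and put
$f_\chi(\alpha):=P(\alpha,\chi)M_a(\chi)$.

By \eqref{trunc}, we have $|k(\chi)|\gg1$ on $X(R)$. So Proposition \ref{prop:var} shows
that $|\Psi(\chi)|\gg1$ for all but $O(w^{-a}h)$ characters in $X(R)$. For these,
\eqref{Vlower} gives
\begin{equation}\label{low}
|f_\chi(a)|\gg a^{-1}Y^aV(a\ell)^{-8}\gg a^{-1}V .
\end{equation}
Next apply Proposition \ref{prop:upper} with $\theta=5a$. By Markov's inequality, all but
$O(D^{-a}h)$ characters satisfy
\begin{equation}\label{high}
\frac1{2\pi}\int_0^{2\pi}|f_\chi(a+4ae^{it})|^2dt\le a^{-2}V^2D^{21a}.
\end{equation}

Suppose that $\chi$ satisfies \eqref{low} and \eqref{high}. Then $M_a(\chi)\ne0$.
Jensen's formula on the disc $|\alpha-a|\le4a$ gives
\[
(\log4)\ord_{s=1/2}L(s,\chi)\le\tfrac{21}2\,a\log D+O(1).
\]
Since $a\log D\ge1$, there is $C=C(F,R)$ such that
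\begin{equation}\label{tail}
\#\{\chi\in X(R):\ \ord_{s=1/2}L(s,\chi)\ge Ca\log D\}\ll e^{-\kappa a\log D}\,h .
\end{equation}

Given $m$, take $a=m/(C\log D)$ if this lies in $[1/\ell,10^{-3}]$. Then \eqref{tail} is
the required bound, as $h\asymp\#X(R)$. If this value of $a$ is less than $1/\ell$, then
$m$ is bounded and there is nothing to prove. If it exceeds $10^{-3}$, we use
\eqref{tail} with $a=10^{-3}$. This suffices after decreasing $c$, since by
\eqref{trivord} only $m\ll\log D$ need be considered. \qed

\end{document}
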